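\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage{natbib}
\bibpunct{[}{]}{,}{a}{}{;}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\cost}{\mathit{cost}}
\newcommand{\OPT}{\mathit{OPT}}
\newcommand{\WFA}{\mathit{WFA}}

\begin{document}

\title{The Optimal Competitive Ratio of Online Transportation\\
and the Value of One Spare Driver per Site}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study online transportation. Drivers wait at $k$ sites of a metric space, with any number of drivers at each site. Riders appear one at a time at points chosen by an adversary. Each must be given a driver at once, at a cost equal to their distance. Kalyanasundaram and Pruhs conjectured in 1998 that a deterministic algorithm can stay within a factor $2k-1$ of the \emph{ex post} optimum, which would be best possible. We prove this conjecture. The work function algorithm is $(2m+1)$-competitive, where $m\le k-1$ is the number of sites that run out of drivers before the last rider appears. We then show that a little excess supply changes the answer exponentially. With one spare driver at each site, a deterministic algorithm is $O(\log^3 k)$-competitive in every metric space.
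\end{abstract}

\section{Introduction}

Supply is often held in bulk at a few places. Ambulances wait at stations, rental cars at depots, and parking spaces in garages. Demand can appear anywhere, and it has to be served before later demand is known. This is the \emph{online transportation problem}. We call the units of supply `drivers', the places where they wait `sites', and the units of demand `riders'.

An algorithm is judged by its competitive ratio, the largest factor by which its total distance can exceed that of the best matching in hindsight. With one driver at each of $k$ sites, the best deterministic ratio is $2k-1$. It is natural to expect that stocking a site with more drivers does not make the problem harder, and \citet{KP98} conjectured that $2k-1$ can be attained for all capacities. The guarantee for the unit-capacity problem does not give this, because it grows with the number of drivers. The first bound linear in $k$ was found only recently, by \citet{HI25}.

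A point of comparison is the analysis of excess supply by \citet{AALS22}. For random points on a line, they follow a walk that rises at each driver and falls at each rider. The area between this walk and the axis is the cost of a balanced market. When supply exceeds demand, the walk cuts the line into short slices with one spare driver each, and long matches require long stretches of exhausted supply. Shortages and single spare drivers also appear in our results, which concern arbitrary metric spaces and adversarial riders.

First, we prove the conjecture. To each site we attach a quantity that we call its \emph{shortage}. Seen from the left end of a line, it is twice the area of the negative part of the walk. In any metric space, it never decreases and never exceeds twice the optimal cost. We show that when the site nearest to a rider is exhausted, the growth of that site's shortage pays for the extra cost of the work function algorithm. Each exhausted site therefore adds at most $2$ to the competitive ratio, however many drivers it held.

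Next, we ask what excess supply is worth in this model. If $k$ equal sites hold $(1+\epsilon)$ drivers per rider in total, we determine the optimal ratio exactly. It is about $2k/(1+\epsilon)$, so aggregate excess helps little. Local excess is different. Suppose that the algorithm has one more driver than the benchmark at every site. Then a deterministic algorithm is $O(\log^3 k)$-competitive, even if the spare drivers are a vanishing fraction of the supply.

\subsection{Related work}

The ratio $2k-1$ for unit capacities, and the matching lower bound, are due to \citet{KP93} and \citet{KMV94}. For general capacities, \citet{HI25} obtained $8k-5$, \citet{AMPU26} gave a simpler linear bound, and \citet{SDR26} improved the guarantee further. To our knowledge, no bound with leading constant $2$ was known. The algorithm we analyze is not new. Work function algorithms for online matching were proposed by \citet{KP98} and studied on the line by \citet{KN03}.

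Randomization gives polylogarithmic ratios against an oblivious adversary \citep{MNP06,BBGN14}. We use the $O(\log^2 k)$ bound of \citet{KPS23}, which depends only on the number of sites.

Excess supply was introduced to the adversarial model by \citet{KP00}, who obtained a constant ratio when every capacity is doubled. \citet{CPU08} considered one spare driver per site. They gave a deterministic polylogarithmic algorithm for hierarchically separated trees, but needed randomization for general metrics. To our knowledge the deterministic case has remained open since, with no bound better than $O(k)$. For excess supply with random locations, see \citet{AALS22}, \citet{BFP23} and \citet{Kan25}.

Several of our tools come from the study of server problems. The telescoping sum in Section~\ref{sec:wfa} is the extended cost method of \citet{CL92}. Lemma~\ref{lem:step} is an analogue of the duality lemma of \citet{KoP95}, and a potential with one term per point goes back to the analysis of task systems by \citet{BLS92}. Section~\ref{sec:spare} uses the greedy spanner of \citet{ADDJS93} and the standard device of following a virtual configuration lazily. Our lower bounds are the usual star constructions.

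\section{Model and Main Results}

\subsection{Sites, riders and matching algorithms}

Fix a metric space with distance $d$ and a set $S$ of $k$ distinct points, the \emph{sites}. Site $v$ holds $b_v\ge1$ drivers. We treat drivers as distinct objects and measure distances to a driver from its site. Riders $r_1,\ldots,r_n$ appear in this order at arbitrary points, where $n\le\sum_v b_v$. We write $R_t=\{r_1,\ldots,r_t\}$, and riders at the same point are again distinct objects.

An online algorithm knows the sites and their capacities. On seeing $r_t$, it must give that rider an unused driver, and the choice is final. A site is \emph{exhausted} once all its drivers are used.

For a matching $M$ of riders to drivers, let $d(M)$ be the sum of the distances of its pairs. For a set $R$ of riders and an equally large set $D$ of drivers, let $w(R,D)$ be the least value of $d(M)$ over perfect matchings between $R$ and $D$. Three algorithms appear below.
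\begin{itemize}
\item The \emph{omniscient} algorithm sees all riders in advance. Its cost is $\OPT=\min_{|D|=n}w(R_n,D)$.
\item The \emph{greedy} algorithm gives each rider a nearest unused driver.
\item The \emph{work function} algorithm, $\WFA$, keeps the set $D_{t-1}$ of drivers it has used. It gives $r_t$ a driver $y\notin D_{t-1}$ that minimizes
\begin{equation}\label{eq:rule}
d(r_t,y)+w(R_t,\,D_{t-1}\cup\{y\}),
\end{equation}
with ties broken in any fixed way.
\end{itemize}
An algorithm is $c$-\emph{competitive} if its cost is at most $c\cdot\OPT$ on every instance, with no additive term. For a randomized algorithm we take the expected cost on each fixed sequence of riders.

Rule \eqref{eq:rule} can be evaluated with at most $k$ minimum cost matchings. Its second term lets the algorithm recover from earlier mistakes. For example, take $k\ge4$ and $0<\eta<1$. Put single drivers at $-1-\eta,1,2,4,\ldots,2^{k-2}$ on a line, and let riders appear at $0,1,2,4,\ldots,2^{k-2}$. Then $\OPT=1+\eta$. Greedy is pushed all the way to the right and pays more than $2^{k-1}$. The work function algorithm turns back at the third rider and pays $5+\eta$.

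\subsection{The work function algorithm and the cost of an exhausted site}

Our main result is the following.

\begin{theorem}\label{thm:main}
Run the work function algorithm on any instance, and let $m$ be the number of sites that are exhausted when the last rider appears. Then
\[
\cost(\WFA)\le(2m+1)\,\OPT .
\]
In particular, the algorithm is $(2k-1)$-competitive for all metric spaces and all capacities.
\end{theorem}

The second statement follows from the first because the last rider finds an unused driver, so $m\le k-1$.

\subsection{The value of excess supply in the aggregate}

Theorem~\ref{thm:main} improves when demand is too small to exhaust many sites. For equal capacities the improved bound is exact.

\begin{theorem}\label{thm:exact}
Suppose that each of $k$ sites holds $b$ drivers and that $1\le n\le kb$ riders appear. The best ratio that a deterministic algorithm can guarantee over all metric spaces is
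\[
2\Big\lfloor\frac{n-1}{b}\Big\rfloor+1,
\]
and the work function algorithm attains it.
\end{theorem}

For $n=kb$ this is $2k-1$. For $kb=(1+\epsilon)n$ it is within $2$ of $2k/(1+\epsilon)$.

\subsection{What if every site has one spare driver?}

Now give the online algorithm $b_v+1$ drivers at each site $v$. The benchmark $\OPT$ keeps $b_v$ drivers at $v$, and still $n\le\sum_v b_v$.

\begin{theorem}\label{thm:spare}
Let $k\ge2$, and suppose that the online algorithm has one spare driver at each site.
\begin{enumerate}
\item\label{part:up} There is a deterministic algorithm that is $O(\log^3k)$-competitive for all metric spaces and all capacities.
\item\label{part:low} No deterministic algorithm guarantees a ratio below $2H_k-1$ for all metric spaces and capacities, where $H_k=\sum_{i\le k}1/i$.
\end{enumerate}
\end{theorem}

We do not close the gap between the two parts. Part~\ref{part:up} comes from a general reduction: a randomized $\rho$-competitive algorithm without spare drivers yields a deterministic $O(\rho\log k)$-competitive algorithm with them. Any improvement for randomized algorithms therefore carries over.

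\section{The Market without Spare Drivers}

This section proves Theorems~\ref{thm:main} and~\ref{thm:exact}. Section~\ref{sec:short} defines the shortage and relates it to the walk. Section~\ref{sec:struct} records an exchange property of matchings, and Section~\ref{sec:wfa} combines the two. The lower bound is in Section~\ref{sec:low}.

\subsection{A metric version of the walk}\label{sec:short}

Fix a site $v$. For a rider $r$ and a driver $y$, let
\[
c_v(r,y)=d(r,y)+d(y,v)-d(r,v).
\]
This is the detour that $r$ makes by visiting $y$ on the way to $v$. The triangle inequality gives
\begin{equation}\label{eq:detour}
0\le c_v(r,y)\le 2\,d(r,y).
\end{equation}
For a matching $N$, let $c_v(N)$ be the sum of $c_v$ over its pairs. The \emph{shortage} of $v$ at time $t$ is
\[
F_v(t)=\min\{c_v(N):\ N\text{ matches the riders of $R_t$ to distinct drivers}\}.
\]
The minimum ranges over all drivers, so $F_v(t)$ does not depend on any algorithm.

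\begin{lemma}\label{lem:short}
For every site $v$,
\[
0=F_v(0)\le F_v(1)\le\cdots\le F_v(n)\le2\,\OPT .
\]
\end{lemma}

\begin{proof}
Take a matching that attains $F_v(t)$ and delete the pair containing $r_t$. Since $c_v\ge0$, this shows $F_v(t-1)\le F_v(t)$. For the last inequality, apply the upper bound in \eqref{eq:detour} to each pair of the omniscient matching.
\end{proof}

The next observation is not needed in the proofs, but it explains the definition. Write $x^+=\max(x,0)$.

\begin{proposition}
Suppose that the metric space is the real line and that no rider or driver lies to the left of $v$. Let $W_t(x)$ be the number of drivers in $(-\infty,x]$ minus the number of riders of $R_t$ in $(-\infty,x]$. Then
\[
F_v(t)=2\int(-W_t(x))^+\,dx .
\]
\end{proposition}

\begin{proof}
Here $c_v(r,y)=2(y-r)^+$. Thus $c_v(N)$ is twice the integral over $x$ of the number of pairs with $r\le x<y$. That number is at least $(-W_t(x))^+$. Equality holds for all $x$ when the riders are matched in order to the $t$ leftmost drivers.
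\end{proof}

So $F_v$ measures how far a lack of supply forces riders away from $v$. On a line the walk of \citet{AALS22} records this. A general metric space has no single walk, so we keep one shortage for each site.

\subsection{Exchanging pairs between two matchings}\label{sec:struct}

\begin{lemma}\label{lem:exchange}
Let $M$ be a perfect matching between $R_{t-1}$ and a set $D$ of drivers. Let $N$ be a perfect matching between $R_t$ and a set $Z$ of drivers. Then there are a driver $y\in Z\setminus D$, a perfect matching $M'$ between $R_t$ and $D\cup\{y\}$, and a perfect matching $N'$ between $R_{t-1}$ and $Z\setminus\{y\}$ such that
\[
d(M')+d(N')=d(M)+d(N).
\]
\end{lemma}

\begin{proof}
In the symmetric difference of $M$ and $N$, the rider $r_t$ has degree one, every other rider has degree zero or two, and every driver has degree at most two. The component of $r_t$ is therefore a path $P$ that ends at a driver $y$. This path leaves riders along edges of $N$ and leaves drivers along edges of $M$. Hence $y$ is covered by $N$ and not by $M$, that is, $y\in Z\setminus D$. Let $M'=M\triangle P$ and $N'=N\triangle P$. These matchings cover the stated sets, and together they use the same edges as $M$ and $N$, with multiplicity.
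\end{proof}

\subsection{Analysis of the work function algorithm}\label{sec:wfa}

Let $y_t$ be the driver that $\WFA$ gives to $r_t$, so that $D_t=D_{t-1}\cup\{y_t\}$. Define
\[
E_t=d(r_t,y_t)+w(R_t,D_t)-w(R_{t-1},D_{t-1}),
\]
with $w(\emptyset,\emptyset)=0$. The sum telescopes:
\begin{equation}\label{eq:tele}
\sum_{t=1}^nE_t=\cost(\WFA)+w(R_n,D_n)\ \ge\ \cost(\WFA)+\OPT .
\end{equation}
By rule \eqref{eq:rule}, every driver $y\notin D_{t-1}$ satisfies
\begin{equation}\label{eq:any}
E_t\le d(r_t,y)+w(R_t,D_{t-1}\cup\{y\})-w(R_{t-1},D_{t-1}).
\end{equation}
The following lemma is the heart of the proof. Its bounds do not involve $D_{t-1}$, apart from whether $v$ is exhausted.

\begin{lemma}\label{lem:step}
Let $v$ be a site and let $1\le t\le n$.
\begin{enumerate}
\item\label{part:free} If $v$ is not exhausted when $r_t$ appears, then $E_t\le2\,d(r_t,v)$.
\item\label{part:full} In all cases, $E_t\le2\,d(r_t,v)+F_v(t)-F_v(t-1)$.
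\end{enumerate}
\end{lemma}

\begin{proof}
Let $M$ be a matching that attains $w(R_{t-1},D_{t-1})$.

For Part~\ref{part:free}, let $y$ be an unused driver at $v$. Adding the pair $(r_t,y)$ to $M$ shows that $w(R_t,D_{t-1}\cup\{y\})\le d(M)+d(r_t,v)$. Now apply \eqref{eq:any}.

For Part~\ref{part:full}, let $N$ attain $F_v(t)$. Apply Lemma~\ref{lem:exchange} to $M$ and $N$, obtaining $y$, $M'$ and $N'$. The driver $y$ is not in $D_{t-1}$, so \eqref{eq:any} gives
\begin{equation}\label{eq:one}
E_t\le d(r_t,y)+d(M')-d(M)=d(r_t,y)+d(N)-d(N').
\end{equation}
The matching $N'$ covers the same riders as $N$ except $r_t$, and the same drivers except $y$. In $c_v(N)-c_v(N')$, the distances from all other riders and drivers to $v$ therefore cancel:
\[
c_v(N)-c_v(N')=d(N)-d(N')+d(y,v)-d(r_t,v).
\]
We have $c_v(N)=F_v(t)$ and $c_v(N')\ge F_v(t-1)$. Hence
\begin{equation}\label{eq:two}
d(N)-d(N')\le F_v(t)-F_v(t-1)+d(r_t,v)-d(y,v).
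\end{equation}
Substitute \eqref{eq:two} into \eqref{eq:one} and use $d(r_t,y)-d(y,v)\le d(r_t,v)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $a_t$ be a site nearest to $r_t$. Every matching pays at least $d(r_t,a_t)$ for $r_t$, so
\begin{equation}\label{eq:near}
\sum_{t=1}^nd(r_t,a_t)\le\OPT .
\end{equation}
Let $C$ be the set of the $m$ sites that are exhausted when $r_n$ appears. We claim that for every $t$,
\[
E_t\le2\,d(r_t,a_t)+\sum_{v\in C}\big(F_v(t)-F_v(t-1)\big).
\]
Every term in the sum is nonnegative by Lemma~\ref{lem:short}. If $a_t\notin C$, then $a_t$ is not exhausted when $r_t$ appears, and the claim follows from Part~\ref{part:free} of Lemma~\ref{lem:step}. If $a_t\in C$, it follows from Part~\ref{part:full} with $v=a_t$.

Sum the claim over $t$. By \eqref{eq:tele}, \eqref{eq:near} and Lemma~\ref{lem:short},
\[
\cost(\WFA)+\OPT\ \le\ 2\,\OPT+\sum_{v\in C}F_v(n)\ \le\ (2m+2)\,\OPT .\qedhere
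\]
\end{proof}

\subsection{A matching lower bound}\label{sec:low}

The \emph{star} has $k$ sites at distance $1$ from a center and at distance $2$ from each other. To \emph{flood} a site is to place $b$ consecutive riders on it.

\begin{proof}[Proof of Theorem~\ref{thm:exact}]
Let $q=\lfloor(n-1)/b\rfloor$, so that $q\le k-1$. The first $n-1$ riders exhaust at most $q$ sites. The upper bound therefore follows from Theorem~\ref{thm:main}.

For the lower bound, use the star and place the first rider at the center. Then play $q$ rounds. Before round $j$, the adversary has flooded $j-1$ sites and placed $1+(j-1)b$ riders. The flooded sites hold only $(j-1)b$ drivers, so some other site has a used driver. The adversary floods that site. At least one of the new riders must be served from elsewhere, at cost $2$. The algorithm thus pays at least $1+2q$.

Finally, place the remaining $n-1-qb\le b-1$ riders on one site that was never flooded. The omniscient algorithm serves the first rider from that site and every other rider on the spot, so $\OPT=1$.
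\end{proof}

\section{The Market with One Spare Driver per Site}\label{sec:spare}

We now prove Theorem~\ref{thm:spare}. The average behavior of a randomized algorithm is a deterministic fractional matching, and our task is to round it online. On a line one can do this by rounding the net flow across each gap between sites. There are fewer gaps than sites, which is why a single spare driver per site can be enough.

Section~\ref{sec:net} replaces a general metric by a network with almost as few edges as the line. Section~\ref{sec:round} rounds flows on that network, and Section~\ref{sec:alg} turns the rounded flows into a matching.

\subsection{A sparse network on the sites}\label{sec:net}

Let $\sigma=4\lfloor\log_2k\rfloor+4$. An edge $e=\{u,v\}$ between two sites has length $d_e=d(u,v)>0$.

\begin{lemma}\label{lem:net}
There are a graph $H$ on $S$ and numbers $\alpha(e,v)\in\{0,\frac12,1\}$, one for each edge $e$ and each endpoint $v$ of $e$, with the following properties.
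\begin{enumerate}
\item Any two sites $u,v$ are joined in $H$ by a path of length at most $\sigma\,d(u,v)$.
\item For each edge $e=\{u,v\}$ we have $\alpha(e,u)+\alpha(e,v)=1$.
\item For each site $v$ we have $\sum_{e\ni v}\alpha(e,v)\le\frac32$.
\end{enumerate}
\end{lemma}

\begin{proof}
Scan the pairs of sites in order of nondecreasing distance. Add a pair to $H$ unless it is already joined by a path with at most $\sigma$ edges. The edges of such a path are no longer than the pair's distance, which gives the first property. Also, $H$ has no cycle with at most $\sigma$ edges, since the last edge of that cycle would not have been added.

We claim that every set $U$ of sites spans at most $\frac32|U|$ edges. Otherwise take a minimal set $U$ that spans more, and consider the subgraph it induces. Every vertex has degree at least $2$, because deleting a vertex of smaller degree would leave a smaller violating set. No two vertices of degree $2$ are adjacent, because deleting both would remove only three edges and again leave a violating set.

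It follows that every non-backtracking walk in this subgraph can be extended by two steps in at least two ways. For $j=\lfloor\log_2k\rfloor+1$, there are then at least $2^j>k$ such walks of length $2j$ from a fixed vertex. Two of them end at the same vertex, and their union contains a cycle with at most $4j=\sigma$ edges. This contradiction proves the claim.

Take two copies of each edge and three copies of each site. By the claim and Hall's theorem, the edge copies can be matched to distinct copies of their endpoints. Let $\alpha(e,v)$ be half the number of copies of $e$ that are matched to copies of $v$.
\end{proof}

For each edge $e$, choose an endpoint $v$ with $\alpha(e,v)\ge\frac12$ and call it the \emph{owner} of $e$. Each site owns at most three edges. Let $A(v)$ be the set of edges that $v$ owns, and let $B(v)$ be the set of the other edges at $v$.

\subsection{Rounding a flow online}\label{sec:round}

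A \emph{flow} $f$ on $H$ specifies the net amount $f(e,v)$ that enters $v$ along $e$, where $f(e,u)=-f(e,v)$ for $e=\{u,v\}$. Write
\[
\partial f(v)=\sum_{e\ni v}f(e,v),\qquad \|f\|=\sum_{e=\{u,v\}}d_e\,|f(e,v)|,
\]
where the second sum counts each edge once.

\begin{lemma}\label{lem:round}
There is a deterministic online rule that receives flows $f_0=0,f_1,f_2,\ldots$ and returns integer flows $g_0=0,g_1,g_2,\ldots$ such that, for every $t$ and every site $v$,
\[
\partial g_t(v)<\partial f_t(v)+2
\qquad\text{and}\qquad
\sum_{\tau\le t}\|g_\tau-g_{\tau-1}\|\le210\sum_{\tau\le t}\|f_\tau-f_{\tau-1}\| .
\]
\end{lemma}

\begin{proof}
Let $\theta=1/10$. For the current flows $f$ and $g$, define
\[
x(e,v)=g(e,v)-f(e,v)-\alpha(e,v),\qquad
T_v(\ell)=\sum_{e\in B(v):\ d_e>\ell}x(e,v)\quad(\ell\ge0).
\]
Note that $x(e,u)+x(e,v)=-1$ for $e=\{u,v\}$. A \emph{push} from $v$ along $e$ sends one more unit of $g$ from $v$ to $u$. It lowers $x(e,v)$ by $1$ and raises $x(e,u)$ by $1$. After each change of $f$, apply the following two rules, in any fixed order, for as long as one of them applies.
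\begin{itemize}
\item[(a)] If $e\in A(v)$ and $x(e,v)>\theta$, push from $v$ along $e$.
\item[(b)] If $T_v(0)>\theta$, push from $v$ along a shortest edge $e\in B(v)$ with $x(e,v)>0$.
\end{itemize}
When neither rule applies, every site $v$ satisfies
\[
\partial g(v)-\partial f(v)=\sum_{e\ni v}\alpha(e,v)+\sum_{e\in A(v)}x(e,v)+T_v(0)\le\tfrac32+3\theta+\theta<2 .
\]

To bound the pushes, use the potential
\[
\Psi=\frac1\theta\sum_v\int_0^\infty T_v(\ell)^+\,d\ell+\frac2{\theta^2}\sum_v\sum_{e\in A(v)}d_e\,x(e,v)^+ .
\]
It is nonnegative, and initially zero because all $x(e,v)\le0$. Each edge enters the first term only through its non-owner, for $\ell<d_e$, and the second term only through its owner. Changing $f$ by $\delta$ on $e$ therefore raises $\Psi$ by at most $(1/\theta+2/\theta^2)\,d_e|\delta|=210\,d_e|\delta|$. We check that each push along $e$ lowers $\Psi$ by at least $d_e$.

In a push of type (a), $x(e,v)^+$ falls by at least $\theta$. The second term thus falls by at least $2d_e/\theta$, while the first rises by at most $d_e/\theta$.

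In a push of type (b), all edges of $B(v)$ that are shorter than $e$ have $x(\cdot,v)\le0$. Before the push we therefore have $T_v(\ell)\ge T_v(0)>\theta$ for all $\ell<d_e$. So the first term falls by at least $d_e$. At the owner $u$, the new value of $x(e,u)$ equals minus the old value of $x(e,v)$, which is negative. So the second term does not rise.

Hence the pushes terminate at every step, and their total length is at most $210\sum_\tau\|f_\tau-f_{\tau-1}\|$.
\end{proof}

\subsection{Analysis of the deterministic algorithm}\label{sec:alg}

We use the following result of \citet{KPS23}.

\begin{theorem}\label{thm:KPS}
For every metric on $k\ge2$ sites and all capacities $b_v$, there is a randomized online algorithm, using no spare drivers, with the following guarantee. On every fixed sequence of at most $\sum_vb_v$ riders located at sites, its expected cost is at most $\rho$ times the optimal cost, where $\rho=O(\log^2k)$.
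\end{theorem}

The case of exactly $\sum_vb_v$ riders implies the general one, by appending a rider at each driver that the optimum leaves unused.

\begin{proof}[Proof of Theorem~\ref{thm:spare}, Part~\ref{part:up}]
Let $a_t$ be a site nearest to $r_t$. For every site $s$ we have $d(a_t,s)\le2\,d(r_t,s)$. The optimal cost for riders at $a_1,\ldots,a_n$ is therefore at most $2\,\OPT$.

Let $p_t(s)$ be the probability that the algorithm of Theorem~\ref{thm:KPS}, run on these riders, serves the $t$-th one from site $s$. This is a deterministic function of $a_1,\ldots,a_t$, and
\[
\sum_{t}p_t(s)\le b_s,\qquad \sum_{t}\sum_sp_t(s)\,d(a_t,s)\le2\rho\,\OPT .
\]
Obtain $f_t$ from $f_{t-1}$ by sending $p_t(s)$ units from $a_t$ to each site $s$ along a shortest path of $H$. Let $N_t(v)$ be the number of $\tau\le t$ with $a_\tau=v$. Then
\[
N_t(v)+\partial f_t(v)=\sum_{\tau\le t}p_\tau(v)\le b_v,
\qquad
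\sum_t\|f_t-f_{t-1}\|\le2\sigma\rho\,\OPT .
\]
Let $g_t$ be the integer flows of Lemma~\ref{lem:round}. The integer $N_t(v)+\partial g_t(v)$ is less than $b_v+2$. Hence
\[
h_t(v):=b_v+1-N_t(v)-\partial g_t(v)\ \ge\ 0 .
\]
This is where the spare driver is used.

Give each driver a marker, placed initially at that driver's site. We maintain that after step $t$ the markers of the unused drivers are distributed as $h_t$. This holds for $t=0$.

At step $t$, let $h'$ be $h_t$ with one more unit at $a_t$. Then $h'-h_{t-1}=\partial(g_{t-1}-g_t)$. Decompose the integer flow $g_{t-1}-g_t$ into unit paths and cycles of total length $\|g_t-g_{t-1}\|$. We can do so with $(h_{t-1}(v)-h'(v))^+$ paths starting at each site $v$ and $(h'(v)-h_{t-1}(v))^+$ paths ending there. Since $h'\ge0$, at most $h_{t-1}(v)$ paths start at $v$, so we can move one marker along each path. The markers are now distributed as $h'$, and at least one of them is at $a_t$. Give $r_t$ the driver of such a marker, and remove the marker.

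The cost of this match is at most $d(r_t,a_t)$ plus the total distance that the removed marker has traveled. Each marker is removed at most once. By \eqref{eq:near} and Lemma~\ref{lem:round}, the total cost is at most
\[
\OPT+\sum_t\|g_t-g_{t-1}\|\ \le\ (1+420\,\sigma\rho)\,\OPT=O(\log^3k)\,\OPT .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:spare}, Part~\ref{part:low}]
Use the star with $b_v=b>k$ for all $v$. Place $b$ riders at the center, and then play $k-1$ rounds. Before round $j$ there are $jb$ riders, and the $j-1$ flooded sites serve at most $(j-1)(b+1)$ of them. One of the other $k-j+1$ sites therefore has at least $(b-k)/(k-j+1)$ used drivers. The adversary floods it. At least $(b-k)/(k-j+1)-1$ of the new riders must be served from elsewhere, at cost $2$ each.

In total the algorithm pays at least $b+2(b-k)(H_k-1)-2k$. The omniscient algorithm serves the first $b$ riders from the site that was never flooded, so $\OPT=b$. The ratio of these two quantities tends to $2H_k-1$ as $b\to\infty$.
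\end{proof}

\end{document}
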